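\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\renewcommand\P{\mathbb P}
\newcommand\cO{\mathcal O}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}

\begin{document}

\title[Lang's conjecture for product-quotient surfaces]{The geometric Lang conjecture for product-quotient surfaces with many branch points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
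Lang conjectured that a surface of general type contains only finitely many rational and elliptic curves. We prove this for all surfaces birational to a quotient $(C_1\times C_2)/G$ by a diagonal action, provided that $C_1$ and $C_2$ are $G$-covers of $\P^1$ with at least $5000$ branch points each. The finite group $G$ and the position of the branch points are arbitrary. More generally, the curves of any given geometric genus on such a surface form a bounded family. The result covers the simply connected surfaces $z^2=f_1(x)f_2(y)$ for all squarefree polynomials of large degree, which have $c_1^2<c_2/2$. It implies a uniform bound for the number of nonconstant points on the quadratic twists, over a function field, of any hyperelliptic curve of large genus. The proof uses polynomials vanishing on a configuration of lines and on a finite set of fat points.
\end{abstract}
\keywords{product-quotient surface, Lang conjecture, linear series, quadratic twist}
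\subjclass[2020]{14J29, 14G05, 14C20, 32Q45}
\maketitle

\section{Introduction}
The theorems of de Franchis and Faltings say that a curve of genus at least two has few points over a function field or a number field. The corresponding questions for surfaces of general type lead at once to the curves of genus zero and one lying on them. According to the geometric Lang conjecture \cite{Lang}, there are only finitely many such curves. Bogomolov proved this when $c_1^2>c_2$, see \cite{Bog}, \cite{Des}, and Miyaoka \cite{Miy} made his theorem effective. For smaller $c_1^2$ there are results on very general members of some families, for example \cite{DEG}, on surfaces with sufficiently many rational double points \cite{BO}, \cite{RR}, \cite{BTV}, and on certain towers of cyclic covers \cite{GU}. We study the conjecture for the following class of complex surfaces.

\begin{definition}[Regular product-quotient surface]\label{def: PQ}
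Let a finite group $G$ act faithfully on smooth connected projective curves $C_1$ and $C_2$, with $C_i/G\cong\P^1$. The minimal resolution $S$ of the quotient $(C_1\times C_2)/G$ by the diagonal action is a \emph{regular product-quotient surface}. We denote by $n_i$ the number of branch points of $C_i\to\P^1$.
\end{definition}

\subsection*{Curves on product-quotient surfaces}
Grivaux, Restrepo Velasquez and Rousseau \cite{GRR} proved Lang's conjecture for product-quotient surfaces with $p_g=0$ and $c_1^2=6$. Bakker and Tsimerman \cite{BT} treated diagonal quotients of products of modular curves of large prime level. Our main result depends only on the number of branch points. We write $g(\Gamma)$ for the geometric genus of an irreducible curve $\Gamma$.

\begin{theorem}\label{thm: main}
Let $S$ be a regular product-quotient surface with $n_1,n_2\geq 5000$. Then $S$ is of general type and contains only finitely many irreducible curves of geometric genus $0$ or $1$. Moreover, all irreducible curves $\Gamma\subset S$ outside a bounded family satisfy
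$$K_S\cdot\Gamma\leq 20000\,(g(\Gamma)-1).$$
In particular, the curves of any given geometric genus form a bounded family.
\end{theorem}

\begin{remark}
We have not optimized the number $5000$. The surface is of general type as soon as $n_1,n_2\geq5$, and our argument does not settle the conjecture when one of the $n_i$ is small. It also makes no claim about transcendental entire curves.
\end{remark}

\subsection*{Quadratic twists}
The case $|G|=2$ already lies outside the known numerical criteria. Let $f_1,f_2$ be squarefree of even degrees $n_1,n_2\geq 6$. The double cover of $\P^1\times\P^1$ given by
$$z^2=f_1(x)f_2(y)$$
has $\ell=n_1n_2$ nodes. Its resolution is simply connected, with $c_1^2=(n_1-4)(n_2-4)$ and $c_2=(c_1^2+3\ell)/2$. Thus $c_1^2<c_2/2$, and the criterion $c_1^2-c_2+\frac89\ell>0$ of \cite{BTV} fails in every degree.

For $f_1=f_2$ this surface parametrizes pairs of points on a common quadratic twist of a hyperelliptic curve. We obtain from it the following unconditional function field case of the uniformity predicted by Caporaso, Harris and Mazur \cite{CHM}.

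\begin{corollary}\label{cor: twists}
Let $f\in\C[x]$ be squarefree of degree at least $5000$ and let $\gamma\geq0$. There is a number $N(f,\gamma)$ such that, for every function field $K/\C$ of genus $\gamma$ and every $D\in K^*$, the equation
$$Dw^2=f(x)$$
has at most $N(f,\gamma)$ solutions $(x,w)\in K^2$ with $x\notin\C$.
\end{corollary}

The bound involves neither the number of zeros and poles of $D$ nor a Mordell--Weil rank. Theorem \ref{thm: main} and Corollary \ref{cor: twists} are proved in Section \ref{sec: surfaces}.

\subsection*{Functions sharing two sets}
Both results follow from a statement in which the group no longer appears.

\begin{definition}[Shared sets]\label{def: share}
Let $A,B\subset\P^1$ be finite, and let $x,y\colon T\to\P^1$ be nonconstant maps from a smooth connected projective curve. A point of $x^{-1}(A)\cup y^{-1}(B)$ is \emph{good} if $x$ and $y$ are both unramified there. We say that $(x,y)$ \emph{shares} $(A,B)$ if every good point belongs to $x^{-1}(A)\cap y^{-1}(B)$.
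\end{definition}

\begin{theorem}\label{thm: share}
Let $A,B\subset\P^1$ be finite sets with at least $5000$ elements each. There is a number $d$, depending only on $A$ and $B$, with the following property. If $(x,y)$ shares $(A,B)$ and
$$2g(T)-2\leq\frac1{5000}\max\{|A|\deg x,\;|B|\deg y\},$$
then the image of $T$ in $\P^1\times\P^1$ has bidegree at most $(d,d)$.
\end{theorem}

The proof takes up Sections \ref{sec: bounded}, \ref{sec: lines} and \ref{sec: proof}. It starts from a logarithmic form $\eta$ on $T$ which is a variant of a standard auxiliary function in the theory of unique range sets; compare Fujimoto \cite{Fuj}. There one counts the zeros and poles of the auxiliary function directly, which works when the polynomial defining the set has few critical points. Here we regard the values of $\eta$ at the good points as incidences of $T$ with a fixed configuration of $|A||B|$ lines, and we interpolate. This gives either a differential equation of the first order, to which Bogomolov's argument applies, or an equation of the second order that can be integrated.

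\section{Two boundedness statements}\label{sec: bounded}
By a \emph{first order equation} we mean a nonzero polynomial $P(x,y;\xi_1,\xi_2)$ which is homogeneous, possibly of degree zero, in $\xi_1,\xi_2$. A curve \emph{satisfies} it if $P(x,y;dx,dy)$ vanishes identically on the curve. The first lemma is the last step of Bogomolov's proof, see \cite{Des}. It rests on Jouanolou's theorem \cite{Jou}: a foliation on a smooth complex projective surface with infinitely many invariant irreducible algebraic curves has a nonconstant rational first integral.

\begin{lemma}\label{lem: first order}
The irreducible curves in $\P^1\times\P^1$ which dominate both factors and satisfy a given first order equation have bounded bidegree.
\end{lemma}
\begin{proof}
Lift each curve to $(\P^1)^3$ by $(x,y,s)$ with $s=dy/dx$. The lift lies on one of the finitely many components $Y$ of the closure of $\{P(x,y;1,s)=0\}$. If $Y$ does not dominate $\P^1\times\P^1$, then it accounts for at most one curve. Otherwise $dy-s\,dx$ is a nonzero rational form on a resolution of $Y$. The strict transforms of all but finitely many of the lifts are invariant curves of the foliation it defines. By Jouanolou's theorem they are finite in number or are components of members of one pencil.
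\end{proof}

We also need a bound which is uniform in a one-parameter family of equations. Related results on correspondences preserving a differential form can be found in \cite{HI}.

\begin{lemma}\label{lem: forms}
For $i=1,2$ let $\varphi_i$ be a rational $1$-form with a pole of order at least two on a smooth connected projective curve $D_i$. The irreducible curves $\Gamma\subset D_1\times D_2$ which dominate both factors and on which $\varphi_1=c\varphi_2$ for some $c\in\C^*$ have bidegree bounded independently of $c$.
\end{lemma}
\begin{proof}
In a local coordinate $z$ at a point of $D_i$ write $\varphi_i=dh+r\,dz/z$, with $h$ meromorphic and $r\in\C$. Up to a holomorphic summand, $h$ does not depend on the coordinate, and its formation commutes with pullback. Let $k_i>0$ be the sum of the pole orders of these local functions $h$ over all points of $D_i$.

On a compact Riemann surface there is a complex valued harmonic function with any finite set of prescribed meromorphic principal parts, see \cite[\S II.4]{FK}. Hence there is a function $F_i$ such that $F_i-h$ is harmonic near every point of $D_i$. On the normalization of $\Gamma$ the principal parts of $F_1$ and $cF_2$ agree. So $F_1-cF_2$ is harmonic everywhere and equals a constant $c'$.

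Near a pole of $h$ of order $k$, choose $z$ with $h=z^{-k}$, so that $F_i=z^{-k}+u$ with $u$ smooth. Then $F_i=\zeta^{-k}$, where $\zeta=z(1+z^ku)^{-1/k}$ is a smooth local coordinate. Outside small neighborhoods of its poles $F_i$ is bounded. It therefore takes every sufficiently large value exactly $k_i$ times.

Now take a general point $p\in D_1$ close to a pole of $F_1$. Every $(p,q)\in\Gamma$ satisfies $F_2(q)=(F_1(p)-c')/c$, so there are at most $k_2$ such points. Thus $\Gamma\to D_1$ has degree at most $k_2$. Likewise $\Gamma\to D_2$ has degree at most $k_1$.
\end{proof}

\section{The configuration of lines}\label{sec: lines}
In this section and the next one, $A,B,T,x,y$ satisfy the hypotheses of Theorem \ref{thm: share}. We choose coordinates so that $A,B\subset\C$.

\begin{notation}
We put $\eps=1/5000$ and
$$n_1=|A|,\quad n_2=|B|,\quad \delta_1=\deg x,\quad\delta_2=\deg y,\quad M=\max\{n_1\delta_1,n_2\delta_2\}.$$
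Let $R_1,R_2$ be the ramification divisors of $x$ and $y$. The hypotheses and the Riemann--Hurwitz formula give
\begin{equation}\label{eq: small}
2g(T)-2\leq\eps M,\qquad \delta_i\leq\eps M,\qquad \deg R_i\leq3\eps M.
\end{equation}
Let $f_1=\prod_{a\in A}(x-a)$ and $f_2=\prod_{b\in B}(y-b)$. For $a\in A$ and $b\in B$ we set
$$\alpha_a=-\frac{f_1''(a)}{f_1'(a)},\qquad \beta_b=\frac{f_2''(b)}{f_2'(b)}.$$
\end{notation}

\begin{lemma}\label{lem: good}
There are at least $(1-9\eps)M$ good points.
\end{lemma}
\begin{proof}
The divisor $x^*A$ has degree $n_1\delta_1$. The points where $x$ ramifies contribute at most $2\deg R_1$ to it. The remaining points which are not good are ramification points of $y$, and they contribute at most $\deg R_2$. By \eqref{eq: small} there are at least $n_1\delta_1-9\eps M$ good points. The same holds with $n_2\delta_2$ in place of $n_1\delta_1$.
\end{proof}

We introduce a nonzero rational function on $T$ and its logarithmic derivative:
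$$\rho=\frac{f_2(y)^2}{f_1(x)^2}\cdot\frac{dx}{dy},\qquad \eta=\frac{d\rho}{\rho}.$$

\begin{lemma}\label{lem: eta}
At a good point lying over $(a,b)\in A\times B$ the form $\eta$ is regular, and its value there is $\alpha_a\,dx+\beta_b\,dy$.
\end{lemma}
\begin{proof}
Use $t=x-a$ as a local coordinate and write $y-b=ut+vt^2+O(t^3)$, where $u\neq0$. Then
$$\frac{(y-b)^2}{(x-a)^2}\cdot\frac{dx}{dy}=\frac{u^2+2uvt+O(t^2)}{u+2vt+O(t^2)}=u+O(t^2).$$
Moreover
$$f_1(x)^2=f_1'(a)^2(x-a)^2\bigl(1-\alpha_a(x-a)+O(t^2)\bigr),\qquad f_2(y)^2=f_2'(b)^2(y-b)^2\bigl(1+\beta_b(y-b)+O(t^2)\bigr).$$
So $\rho$ is a nonzero constant times $1+\alpha_a(x-a)+\beta_b(y-b)+O(t^2)$.
\end{proof}

In other words, the map $(x,y,(dx:dy:\eta))$ from $T$ to $\P^1\times\P^1\times\P^2$ sends each good point to one of the $n_1n_2$ lines
$$\Lambda_{ab}=\{x=a,\ y=b,\ \xi_3=\alpha_a\xi_1+\beta_b\xi_2\}.$$
These lines do not depend on $T$.

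We say that a polynomial $P(x,y;\xi_1,\xi_2,\xi_3)$ has \emph{type} $(k_1,k_2,e)$ if it has degree at most $k_1$ in $x$, degree at most $k_2$ in $y$, and is homogeneous of degree $e$ in $\xi_1,\xi_2,\xi_3$. We write $P|_T$ for the rational $e$-differential $P(x,y;dx,dy,\eta)$. If $P$ vanishes on $\Lambda_{ab}$, then $P|_T$ vanishes at all good points over $(a,b)$. B\'ezout's theorem takes the following form.

\begin{lemma}\label{lem: bezout}
If $P$ has type $(k_1,k_2,e)$ and $P|_T\neq0$, then $P|_T$ vanishes at no more than
$$\Bigl(\frac{k_1}{n_1}+\frac{k_2}{n_2}+11e\eps\Bigr)M$$
good points.
\end{lemma}
\begin{proof}
Put $\Pi=2x^*\infty+2y^*\infty+R_1+R_2$. The poles of $\eta$ are simple and occur at the zeros and poles of $\rho$. A point of $x^{-1}(A)\cup y^{-1}(B)$ is either good or in the support of $R_1+R_2$. Hence Lemma \ref{lem: eta} shows that $dx$, $dy$ and $\eta$ are sections of $K_T+\Pi$. By \eqref{eq: small} this divisor has degree at most $11\eps M$. Now $P|_T$ is a section of
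$$k_1x^*\infty+k_2y^*\infty+e(K_T+\Pi),$$
no good point lies in the support of $\Pi$, and $\delta_i\leq M/n_i$.
\end{proof}

\section{The differential equations}\label{sec: proof}
We are going to construct finitely many first order equations, all depending only on $A$ and $B$. If $T$ satisfies one of them, then Theorem \ref{thm: share} holds for $T$ by Lemma \ref{lem: first order}. Each time such an equation appears we may therefore assume that $T$ does not satisfy it.

This applies in particular when $P|_T=P'|_T=0$ for two fixed coprime polynomials, each homogeneous in $\xi_1,\xi_2,\xi_3$. If one of them does not involve $\xi_3$, then it is a first order equation satisfied by $T$. Otherwise their resultant with respect to $\xi_3$ is one.

\subsection{The fixed component}
Let $m_i=\lfloor2n_i/5\rfloor+1$, so that $0.4\,n_i<m_i\leq0.41\,n_i$. Let $V$ be the space of polynomials of type $(m_1-1,m_2-1,48)$ vanishing on all the lines $\Lambda_{ab}$. The polynomials of this type form a space of dimension $\binom{50}2m_1m_2=1225\,m_1m_2$, and each line imposes at most $49$ conditions. Since $n_1n_2<\frac{25}4m_1m_2$, we get
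\begin{equation}\label{eq: dim V}
\dim V>\frac34\cdot1225\,m_1m_2.
\end{equation}
We have $\frac45+528\eps<1-9\eps$. So Lemmas \ref{lem: good} and \ref{lem: bezout} give $P|_T=0$ for all $P\in V$.

Let $P_0$ be the greatest common divisor of the elements of $V$. The space $V/P_0$ of quotients has no common factor, so it contains two coprime polynomials, which we fix. If $P_0|_T\neq0$, then both vanish on $T$, a case we have excluded. Hence $Z|_T=0$ for one of the finitely many irreducible factors $Z$ of $P_0$.

\begin{lemma}\label{lem: Z}
Let $\kappa_1,\kappa_2$ and $h$ be the degrees of $Z$ in $x$, in $y$ and in $(\xi_1,\xi_2,\xi_3)$. Then
$$h\leq6\qquad\text{and}\qquad\frac{\kappa_1}{n_1}+\frac{\kappa_2}{n_2}<\frac19.$$
\end{lemma}
\begin{proof}
Every element of $V$ is a multiple of $Z$. Thus \eqref{eq: dim V} implies
$$\Bigl(1-\frac{\kappa_1}{m_1}\Bigr)\Bigl(1-\frac{\kappa_2}{m_2}\Bigr)\cdot\frac1{1225}\binom{50-h}2>\frac34.$$
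As $\binom{43}2=903<\frac34\cdot1225$, we have $h\leq6$. The product of the first two factors exceeds $3/4$, so their sum exceeds $\sqrt3$. Therefore $\kappa_1/m_1+\kappa_2/m_2<2-\sqrt3<0.27$. Finally $0.27\cdot0.41<1/9$.
\end{proof}

Write $Z_j=\partial Z/\partial\xi_j$. We may assume that $Z$ involves $\xi_3$, since otherwise it is a first order equation. Then $Z$ and $Z_3$ are coprime, so we may also assume that
\begin{equation}\label{eq: Z3}
Z_3|_T\neq0.
\end{equation}

\subsection{The lines not contained in $Z$}
These lines cut out a finite set on $\{Z=0\}$. We control it with a surface of high multiplicity at each of its points.

\begin{proposition}\label{prop: fat}
Unless $T$ satisfies a first order equation determined by $A,B$ and $Z$, more than $0.66\,M$ good points lie over pairs $(a,b)$ such that $Z$ vanishes on $\Lambda_{ab}$.
\end{proposition}
\begin{proof}
Let $\Sigma\subset\C^3$ consist of the triples $(a,b,s)$ with $(a,b)\in A\times B$ such that $Z$ does not vanish on $\Lambda_{ab}$ but
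$$Z(a,b;1,s,\alpha_a+\beta_bs)=0.$$
By Lemma \ref{lem: Z} we have $|\Sigma|\leq6n_1n_2$. A point of multiplicity $9$ in $\C^3$ imposes $\binom{11}3=165$ conditions, and $990\,n_1n_2<1001(n_1+1)(n_2+1)$. So there is a nonzero polynomial $Q(x,y,s)$, of degrees at most $n_1$, $n_2$ and $1000$ in the three variables, with multiplicity at least $9$ at every point of $\Sigma$.

Homogenizing $Q$ in $s$ gives a first order equation. Suppose that $T$ does not satisfy it. The function $dy/dx$ has degree at most $\deg R_1+2\delta_2\leq5\eps M$. Hence $Q(x,y,dy/dx)$ is a nonzero rational function of degree at most
$$n_1\delta_1+n_2\delta_2+5000\,\eps M\leq3M.$$
Consider a good point over a pair $(a,b)$ such that $Z$ does not vanish on $\Lambda_{ab}$. The functions $x,y,dy/dx$ are regular there. By Lemma \ref{lem: eta} and the equation $Z|_T=0$, their values form a point of $\Sigma$. So $Q(x,y,dy/dx)$ has a zero of order at least $9$ there. It follows that there are at most $M/3$ such good points. By Lemma \ref{lem: good} at least $(\frac23-9\eps)M>0.66\,M$ good points remain.
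\end{proof}

\subsection{The lines contained in $Z$}
Since $2(\lfloor n_i/2\rfloor+1)>n_i$, there are polynomials $p_i,q_i$ of degree at most $n_i/2$, not both zero, such that
$$p_1(a)=\alpha_aq_1(a)\quad\text{for all }a\in A,\qquad p_2(b)=\beta_bq_2(b)\quad\text{for all }b\in B.$$
Here $q_i\neq0$, as otherwise $p_i$ would have $n_i$ roots. We fix these four polynomials.

\begin{proposition}\label{prop: second order}
If $T$ satisfies none of the first order equations above, then
\begin{equation}\label{eq: second order}
\eta=\frac{p_1(x)}{q_1(x)}\,dx+\frac{p_2(y)}{q_2(y)}\,dy.
\end{equation}
\end{proposition}
\begin{proof}
Suppose that $Z$ vanishes on $\Lambda_{ab}$. Differentiating the identity $Z(a,b;\xi_1,\xi_2,\alpha_a\xi_1+\beta_b\xi_2)=0$ shows that $Z_1+\alpha_aZ_3$ and $Z_2+\beta_bZ_3$ vanish on $\Lambda_{ab}$. Hence so do
$$q_1(x)Z_1+p_1(x)Z_3\qquad\text{and}\qquad q_2(y)Z_2+p_2(y)Z_3.$$
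By Proposition \ref{prop: fat}, their restrictions to $T$ vanish at more than $0.66\,M$ good points. By Lemmas \ref{lem: bezout} and \ref{lem: Z}, a nonzero restriction could vanish at no more than
$$\Bigl(\frac12+\frac19+55\eps\Bigr)M<0.63\,M$$
good points. So both restrictions are zero. Euler's identity gives
$$Z_1|_T\,dx+Z_2|_T\,dy+Z_3|_T\,\eta=h\,Z|_T=0.$$
Dividing by $Z_3|_T$, which is allowed by \eqref{eq: Z3}, we obtain \eqref{eq: second order}.
\end{proof}

\subsection{Integration}
It remains to bound the solutions of \eqref{eq: second order}.

\begin{proof}[Proof of Theorem \ref{thm: share}]
By Lemma \ref{lem: first order} and Proposition \ref{prop: second order} we may assume that \eqref{eq: second order} holds. Consider the rational forms
$$\vartheta_1=2\frac{df_1}{f_1}+\frac{p_1}{q_1}\,dx,\qquad \vartheta_2=2\frac{df_2}{f_2}-\frac{p_2}{q_2}\,dy$$
on $\P^1$. Equation \eqref{eq: second order} says that $d\log(dx/dy)=x^*\vartheta_1-y^*\vartheta_2$. Let $t\in T$, and let $e_1,e_2$ be the ramification indices of $x,y$ at $t$. Taking residues gives
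\begin{equation}\label{eq: residues}
\ord_t\frac{dx}{dy}=e_1\res_{x(t)}\vartheta_1-e_2\res_{y(t)}\vartheta_2.
\end{equation}
Fix a $\Q$-linear map $\lambda\colon\C\to\Q$ with $\lambda(1)=1$, and an integer $m>0$ such that all the numbers $m\lambda(\res_z\vartheta_i)$ are integers. By the residue theorem the divisor
$$\sum_{z\in\P^1}m\lambda(\res_z\vartheta_i)\,[z]$$
has degree zero, so it is the divisor of a rational function $W_i$. Applying $m\lambda$ to \eqref{eq: residues}, we see that $(dx/dy)^m$ and $W_1(x)/W_2(y)$ have the same divisor on $T$. Thus
\begin{equation}\label{eq: integrated}
\frac{(dx)^m}{W_1(x)}=c\,\frac{(dy)^m}{W_2(y)}\qquad\text{for some }c\in\C^*.
\end{equation}

Let $D_i\to\P^1$ be the connected cover obtained by adjoining an $m$th root $w_i$ of $W_i$, and put $\varphi_1=dx/w_1$ and $\varphi_2=dy/w_2$. These data do not depend on $T$. Since $\deg q_1<n_1$, there is an $a\in A$ with $q_1(a)\neq0$. Then $\res_a\vartheta_1=2$, so $W_1$ vanishes to order $2m$ at $a$, and $\varphi_1$ has double poles over $a$. In the same way $\varphi_2$ has a double pole.

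A connected finite cover of $T$ maps to $D_1\times D_2$ compatibly with $(x,y)$. By \eqref{eq: integrated}, the forms $\varphi_1$ and $\varphi_2$ are proportional on its image. Lemma \ref{lem: forms} bounds the bidegree of this image in terms of $A$ and $B$. Hence it also bounds the bidegree of the image of $T$ in $\P^1\times\P^1$.
\end{proof}

\section{Product-quotient surfaces}\label{sec: surfaces}
Let $S$ be as in Definition \ref{def: PQ} and put $X=(C_1\times C_2)/G$. Let $A,B\subset\P^1$ be the two branch loci. The projections to $C_1/G$ and $C_2/G$ define functions $x,y$ on $X$ and a generically finite morphism $\pi=(x,y)\colon S\to\P^1\times\P^1$.

\begin{lemma}\label{lem: arc}
Consider a holomorphic arc $t\mapsto\sigma(t)$ in $X$. If $x(\sigma(0))\in A$ and $x\circ\sigma$ is unramified at $0$, then $y(\sigma(0))\in B$. The same holds with the two factors exchanged.
\end{lemma}
\begin{proof}
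Let $(u_1,u_2)\in C_1\times C_2$ lie over $\sigma(0)$, and suppose that $y(\sigma(0))\notin B$. Then $u_2$ has trivial stabilizer. So $C_1\times C_2\to X$ is \'etale at $(u_1,u_2)$, and the arc lifts. Thus $x\circ\sigma$ factors through the Galois cover $C_1\to\P^1$, which ramifies at $u_1$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem: general type}
If $n_1,n_2\geq5$, then $S$ is of general type.
\end{lemma}
\begin{proof}
Let $R$ be the ramification divisor of $\pi$. Let $E\subset S$ be a prime divisor, with multiplicities $e$ in $x^*A$ and $e'$ in $y^*B$, and suppose that $e+e'>0$. Lemma \ref{lem: arc}, applied to an arc transverse to $E$ at a general point, gives $e+e'\geq2$. The Jacobian of $\pi$ vanishes along $E$ to order at least $e+e'-1\geq(e+e')/2$. Hence $2R\geq x^*A+y^*B$. So $2K_S-\pi^*\cO(n_1-4,n_2-4)$ is linearly equivalent to an effective divisor, and $K_S$ is big.
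\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
The surface is of general type by Lemma \ref{lem: general type}. The irreducible curves on which $x$ or $y$ is constant are components of fibers, and they form a bounded family. Let $\Gamma$ be any other irreducible curve and let $T$ be its normalization. By Lemma \ref{lem: arc} the pair $(x,y)$ on $T$ shares $(A,B)$. We use the notation of Section \ref{sec: lines}.

If $2g(\Gamma)-2\leq\eps M$, then $\pi(\Gamma)$ has bidegree at most $(d,d)$ by Theorem \ref{thm: share}. So $\Gamma$ is a component of a divisor in $|\pi^*\cO(d,d)|$, and these curves also form a bounded family. Every curve of genus at most one falls into one of the two bounded families.

Suppose now that $2g(\Gamma)-2>\eps M$. The map $C_1\times C_2\to X$ is \'etale in codimension one. By the Riemann--Hurwitz formula $K_X$ is therefore numerically the pullback of a class of bidegree $(\nu_1,\nu_2)$ with $\nu_i<n_i$. On the minimal resolution, $K_S$ is the pullback of $K_X$ minus an effective exceptional $\Q$-divisor. As $\Gamma$ is not exceptional,
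$$K_S\cdot\Gamma\leq n_1\delta_1+n_2\delta_2\leq2M<20000\,(g(\Gamma)-1).$$
Since $K_S$ is big, it is $\Q$-linearly equivalent to the sum of an ample and an effective $\Q$-divisor. The inequality thus bounds the degree of all curves of a given genus.

Finally, a bounded family containing infinitely many irreducible curves of geometric genus at most one contains a one-parameter family of such curves. They would sweep out $S$, which is impossible on a surface of general type.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: twists}]
Let $C$ be the hyperelliptic curve defined by $f$, and let $S$ be the resolution of the quotient of $C\times C$ by the diagonal involution. It is birational to $z^2=f(x)f(y)$, and Theorem \ref{thm: main} applies to it. Choose a nonzero polynomial $F(x,y)$ vanishing on the finitely many curves of genus at most one in $S$ on which $x$ and $y$ are nonconstant.

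Let $T$ be the curve with function field $K$, and fix a solution $(x_1,w_1)$ with $x_1\notin\C$. Any solution $(x_2,w_2)$ with $x_2\notin\C$ gives a map $T\to S$, namely $(x,y,z)=(x_1,x_2,Dw_1w_2)$. Denote its image by $\Gamma$.

Suppose first that $g(\Gamma)\leq1$ for all these solutions. Then each $x_2$ is a root of the nonzero polynomial $F(x_1,y)\in K[y]$, so there are at most $2\deg F$ solutions.

Otherwise $2\leq g(\Gamma)\leq\gamma$ for some solution. Then $T\to\Gamma$ has degree at most $\gamma-1$, and the degree of $\Gamma$ is bounded by Theorem \ref{thm: main}. So $\deg x_1$ is bounded in terms of $f$ and $\gamma$. The same is then true of the genus of the curve $T'$ with function field $K(\sqrt D)=K(\sqrt{f(x_1)})$. Distinct solutions $(x,w)$ give distinct nonconstant maps $(x,w\sqrt D)\colon T'\to C$. By the effective form of the theorem of de Franchis \cite{HS}, the number of nonconstant maps from $T'$ to a given curve of genus at least two is bounded in terms of $g(T')$.
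\end{proof}

\end{document}
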